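\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Siegel disks with a branch point of non-integer order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Siegel disks of bounded type for maps with a branch point of real or complex order $d$, such as $1+\lambda(z^d-1)/d$. If $d$ is close to an integer $n\ge2$, we prove that the Siegel disk is a quasidisk whose boundary contains the branch point. Nearby maps of the same order are $C^{1+\kappa}$ conjugate on their closed disks. If $d$ is close to $2$ and the rotation number is a quadratic irrational, the boundary is self-similar at the branch point, with a universal scaling factor that is holomorphic in $d$.
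\end{abstract}

\maketitle

\section{Introduction}

The renormalization theory of Siegel disks began with the observations of Manton and Nauenberg \cite{MN} and Widom \cite{Wi}. They found that the boundary of a golden mean Siegel disk is a fractal curve through the critical point, and that it is self-similar there with a universal scaling factor.

For quadratic polynomials with rotation number of bounded type, the work of Douady, Ghys, Herman and \'Swi\k{a}tek \cite{Do,Sw} shows that the boundary is a quasicircle through the critical point. Zhang \cite{Zh} extended this to all rational maps. McMullen \cite{Mc} proved rigidity and self-similarity in the quadratic case. More recent advances include hyperbolicity of renormalization \cite{DLS}, rigidity of critical quasicircle maps \cite{Lim} and rigidity of neutral towers \cite{DLL}.

In these results the order of the critical point is an integer. In real dynamics, universality is also known for orders close to an integer. Cruz and Smania \cite{CS} proved this for unimodal maps near even orders, by treating the order as an analytic parameter. Gorbovickis and Yampolsky obtained it for all bounded combinatorics \cite{GY1} and for critical circle maps \cite{GY2}. We know of no such result for Siegel disks. Here the invariant curve is not given in advance, and the surgery that constructs it needs a single-valued map.

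Let $\lambda=e^{2\pi i\theta}$ with $\theta$ of bounded type. We consider the maps
\begin{equation}\label{model}
z\mapsto 1+\frac{\lambda}{d}\,(z^d-1)
\end{equation}
and their small perturbations of the form $\phi(z^d)$ that fix $1$ with multiplier $\lambda$.

\begin{thmA}
If $d\in\C$ is close enough to an integer $n\geq2$, the Siegel disk is a quasidisk whose boundary contains the branch point $0$. Its closure moves holomorphically with the map.
\end{thmA}

\begin{thmB}
Two such maps with the same $d$ are $C^{1+\kappa}$ conjugate on their closed Siegel disks. In particular the Hausdorff dimension of the boundary depends only on $d$ and $\theta$.
\end{thmB}

\begin{thmC}
If $d$ is close enough to $2$ and $\theta$ is a quadratic irrational, the Siegel disk is asymptotically self-similar at $0$. The scaling factor depends only on $d$ and $\theta$, and is holomorphic in $d$.
\end{thmC}

The results are local in $d$, with neighborhoods that depend on $\theta$. We do not treat orders far from the integers.

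We solve a fixed point equation for the Schwarzian derivative of the linearizer. This equation is holomorphic in $d$ and only involves the map inside the disk, where it is single-valued. Cohomological equations for derivatives of the linearizer were used by Graczyk and Jones \cite{GJ} and by Graczyk and \'Swi\k{a}tek \cite{GS}. Our main step is to invert the linearized equation at $d=n$. The preimages of the disk attached to its boundary, whose geometry was studied in \cite{Pe,Mc}, contain a dominating set in the sense of Luecking \cite{Lu}. Every infinitesimal deformation can therefore be represented on these preimages, where its pullbacks can be summed.

Section 2 fixes notation and Section 3 gives the precise statements. Section 4 contains the a priori bounds. In Section 5 we define the fixed point operator, and in Section 6 we study its derivative at integer orders. Section 7 deals with rescaling limits. The main theorems are proved in Section 8.

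\section{Preliminaries}

\subsection{Some notation}

Fix $n\ge2$ and $\theta$ of bounded type. Then $|\lambda^j-1|\ge c_\theta/j$ for $j\geq 1$, any $m$ consecutive powers of $\lambda$ are $O(1/m)$-dense in the circle, and the denominators $q_k$ of the convergents of $\theta$ have bounded ratios. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$.

For $\zeta$ in the unit disk $\DD$ put
$$t=t(\zeta)=1-|\zeta|,\qquad R=R(\zeta)=|\zeta-1|/t\ge1 .$$
A positive continuous function on a hyperbolic disk is \emph{slow} if its values at points of hyperbolic distance at most $1$ are uniformly comparable.

For $|\beta|\le1$, let $\B_\beta$ be the Banach space of holomorphic functions $x$ on $\DD$ with $x(0)=0$ and
$$\|x\|_\beta=\sup t^{2-\beta}|x(\zeta)|<\infty .$$
We use two classical properties of these spaces, for $|\beta|\le 1/2$.
\begin{itemize}
\item[(B1)] For complex $|s|\le1/2$, the operators $T_s\sum x_m\zeta^m=\sum m^{-s}x_m\zeta^m$ are uniformly bounded from $\B_\beta$ to $\B_{\beta+\operatorname{Re}s}$.
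\item[(B2)] The smooth dyadic decomposition $x=\sum_{i\ge0}x^{(i)}$ of the Taylor series satisfies $\|x^{(i)}\|_\infty\lesssim\max_{t(\zeta)=2^{-i-1}}|x(\zeta)|$. For every set $I$ of indices,
$\|\sum_{i\in I}x^{(i)}\|_\beta\lesssim\sup_{i\in I}2^{-i(2-\beta)}\|x^{(i)}\|_\infty$.
\end{itemize}

Put $\D x(\zeta)=x(\lambda\zeta)-x(\zeta)$. This operator is a bijection of the space of holomorphic functions on $\DD$ vanishing at $0$.

For a locally univalent $h$ with Schwarzian derivative $S_h$, set
$$J(h)=\frac{h''(0)}{h'(0)}\,\zeta+\zeta^2S_h(\zeta).$$
Then $J(h)$ determines $h$ up to affine postcomposition, and $J(h(\lambda\,\cdot))(\zeta)=J(h)(\lambda\zeta)$. If $h(0)=1$, the variation of $J$ in the direction $\dot h=V\circ h$ is
$$\J_hV=V''(1)h'(0)\,\zeta+\zeta^2\,V'''(h)\,h'^2 .$$

\subsection{Quasidisks}

Let $\Q_K$ be the set of univalent maps $h$ on $\DD$ with $h(0)=1$ that extend to $K$-quasiconformal homeomorphisms of $\C$ with $h(1)=0$. For such $h$ we take the branch of $\log h$ that vanishes at $\zeta=0$, and put $h^d=e^{d\log h}$. Write $\delta(\zeta)=t|h'(\zeta)|$, which is comparable to the distance from $h(\zeta)$ to $\partial h(\DD)$.

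Quasisymmetry and area distortion \cite{AIM} give the following, with $\gamma\in(0,1/2]$ and constants that depend only on $K$.
\begin{itemize}
\item[(Q1)] $\delta(\zeta)\lesssim (t(\zeta)/t(\zeta'))^\gamma\delta(\zeta')$ if $\zeta'\in[0,\zeta]$.
\item[(Q2)] $|h(\zeta)|\lesssim(|\zeta-1|/|\zeta'-1|)^\gamma|h(\zeta')|$ if $|\zeta-1|\le4|\zeta'-1|$.
\item[(Q3)] $\operatorname{area}h(A)\lesssim(\operatorname{area}A/r^2)^\gamma|h(\zeta)|^2$ if $A\subset D(1,r)$ and $|\zeta-1|\ge r/4$.
\item[(Q4)] $|\operatorname{Im}\log h|\lesssim1+\big|\log|h|\big|$ on $\DD$.
\end{itemize}
Moreover $h^{-1}$ is H\"older on $h(\overline\DD)$. Any two points of $h(\DD)$ are joined in $h(\DD)$ by a path of length comparable to their distance.

\subsection{Integer orders}

Let $P(z)=1+\lambda(z^n-1)/n$. Let $\Delta$ be its Siegel disk around $1$, and put $\Gamma=\partial\Delta$ and $c=P(0)$.

\begin{theorem}[\cite{Do,Sw,Zh}]\label{zhang}
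The curve $\Gamma$ is a quasicircle through $0$. Thus, for some $K$, there is $h_0\in\Q_K$ with $h_0(\DD)=\Delta$ and $P(h_0(\zeta))=h_0(\lambda\zeta)$.
\end{theorem}

Suppose that $\theta$ is a quadratic irrational whose continued fraction has eventual period $\ell$. For large $k$ the number $\eps=\|q_{k+2\ell}\theta\|/\|q_k\theta\|$ does not depend on $k$, where $\|\cdot\|$ is the distance to $\mathbb Z$. Multiplication by $\eps$ is an automorphism of $\Lambda=\mathbb Z+\theta\mathbb Z$, and the Galois conjugate of $\eps$ is $1/\eps$.

\begin{theorem}[McMullen \cite{Mc}]\label{mcm}
If $n=2$ and $\theta$ is a quadratic irrational, there are $\alpha\ne0$ and $\kappa_0>0$ such that, for real $w\to0$,
$$h_0(e^{2\pi i\eps w})=\alpha\, h_0(e^{2\pi iw})\big(1+O(|w|^{\kappa_0})\big).$$
\end{theorem}

\section{Precise statements of the main results}

Fix a bounded open neighborhood $U$ of $\{z^n:z\in\overline\Delta\}$. For $a=(d,\omega)\in\C\times H^\infty(U)$ near $a_0=(n,0)$, define
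$$F_a(z)=\phi_a(z^d),\qquad \phi_a(y)=1+\frac\lambda d(y-1)+(y-1)^2\omega(y),$$
with $1^d=1$. Then $F_a(1)=1$, $F_a'(1)=\lambda$ and $F_{a_0}=P$. The case $\omega=0$ is \eqref{model}. The \emph{Siegel disk} of $F_a$ is the image, under the linearizing power series at $1$, of the disk of convergence of that series. Let $\mathcal A_r=\{|d-n|<r,\ \|\omega\|_\infty<r\}$.

\begin{theorem}[Quasidisks]\label{main1}
There are $r>0$ and $K$ such that for every $a\in\mathcal A_r$ there is $h_a\in\Q_K$ with
$$F_a(h_a(\zeta))=h_a(\lambda\zeta),\qquad\zeta\in\overline\DD .$$
The radius of convergence of $h_a$ is $1$, and $h_a(\zeta)$ is holomorphic in $a$ for each $\zeta\in\overline\DD$.
\end{theorem}

So $\Delta_a=h_a(\DD)$ is the Siegel disk of $F_a$.

\begin{theorem}[Rigidity]\label{main2}
There are $r,\kappa>0$ with the following property. If $a,b\in\mathcal A_r$ have the same order $d$, then the conjugacy $\Psi=h_b\circ h_a^{-1}:\overline\Delta_a\to\overline\Delta_b$ is bi-Lipschitz. Its derivative extends to a $\kappa$-H\"older function without zeros on $\overline\Delta_a$, and
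$$\Psi(z')-\Psi(z)=\Psi'(z)(z'-z)+O(|z'-z|^{1+\kappa}).$$
\end{theorem}

\begin{theorem}[Self-similarity]\label{main3}
Let $n=2$ and let $\theta$ be a quadratic irrational. There are $r>0$ and a holomorphic function $\alpha(d)$ with $0<|\alpha(d)|<1$ such that, for all $a=(d,\omega)\in\mathcal A_r$,
$$\lim_{w\to0,\ \operatorname{Im}w\ge0}\frac{h_a(e^{2\pi i\eps w})}{h_a(e^{2\pi iw})}=\alpha(d).$$
In particular $F_a^{q_{k+2\ell}}(0)/F_a^{q_k}(0)\to\alpha(d)$.
\end{theorem}

\section{A priori bounds}

In this section $h\in\Q_K$, and the constants depend only on $K$ and $\theta$. Define
$$W_h=t^{3/2}+t^2\,|h'/h|^2\,R^{\gamma/2}.$$
Since $\log h$ is univalent, Koebe's theorem shows that $W_h$ is slow.

\begin{lemma}[Orbit sums]\label{sum}
Let $\zeta\in\DD$, $t=t(\zeta)$ and $R_0\ge1$. Then
$$\sum_{0\le j<1/t,\ R(\lambda^j\zeta)\ge R_0}W_h(\lambda^j\zeta)\lesssim t^{1/2}+R_0^{-\gamma/2}.$$
In particular the sum over all $0\le j<1/t$ is bounded.
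\end{lemma}

\begin{proof}
We may assume $t\le1/2$. For a small constant $c'$, the disks $D_j=D(\lambda^j\zeta,c't)$ with $0\le j<1/t$ are disjoint. By Koebe's theorem,
$$t^2|h'/h|^2(\lambda^j\zeta)\asymp\operatorname{area}h(D_j)/|h(\lambda^j\zeta)|^2.$$
There are $O(2^k)$ indices with $2^k\le R(\lambda^j\zeta)<2^{k+1}$. Their disks lie in $D(1,2^{k+2}t)$ and fill a fraction $O(2^{-k})$ of it. By (Q3), the sum of $t^2|h'/h|^2$ over these indices is $O(2^{-\gamma k})$. Multiply by $2^{\gamma k/2}$ and sum over $k$. The terms $t^{3/2}$ contribute $O(t^{1/2})$.
\end{proof}

For $g$ holomorphic on $\DD$ with $g(0)=0$, put
$$[g](t)=t^2\max_{|\zeta|=1-t}\sum_{0\le j<1/t}|g(\lambda^j\zeta)|.$$

\begin{lemma}[Small divisors]\label{small}
If $[g](t)=O(t^{-1/2})$, then $x=\D^{-1}g$ satisfies
\begin{equation}\label{smalleq}
t^2\max_{|\zeta|=1-t}|x(\zeta)|\lesssim\sum_{i\ge0}8^{-i}[g](2^{-i}t).
\end{equation}
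In particular, if $|g|\le t^{\beta-2}W_h$ with $|\beta|\le1/2$, then $\|x\|_\beta\lesssim1$.
\end{lemma}

\begin{proof}
Let $M(t)=\max_{|\zeta|=1-t}|x|$. The $m$-th Taylor coefficient of $g$ is $O(m^{5/2})$, so that of $x$ is $O(m^{7/2})$. Hence $M(t)=O(t^{-9/2})$.

Choose a denominator $q=q_k$ with $128\pi/t\le q\lesssim1/t$. On the circle $|\zeta|=1-t$, the function $x$ has mean zero and $|x'|\le2M(t/2)/t$. The Denjoy--Koksma inequality gives
$$\Big|\frac1q\sum_{0\le j<q}x(\lambda^j\zeta)\Big|\le\frac{4\pi M(t/2)}{qt}\le\frac{M(t/2)}{32}.$$
For $j<q$ we also have $|x(\lambda^j\zeta)-x(\zeta)|\lesssim t^{-2}[g](t)$. Therefore
$$M(t)\le Ct^{-2}[g](t)+M(t/2)/32.$$
Iterating gives \eqref{smalleq}, because $32^{-i}M(2^{-i}t)\to0$. The last assertion follows from Lemma \ref{sum}.
\end{proof}

Put $\beta_0=\gamma/4$.

\begin{lemma}[Vector fields]\label{field}
Let $y\in\B_\beta$ with $|\beta|\le\beta_0$. There is a unique $V$, holomorphic on $h(\DD)$ and continuous on the closure, with $\J_hV=y$ and $V(0)=V(1)=0$. For $z=h(\zeta)$,
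\begin{gather}
|V''(z)h'(\zeta)|\lesssim\|y\|_\beta\,t^{\beta-1},\qquad |V(z)|+|V'(1)|\lesssim\|y\|_\beta,\label{f1}\\
V'(z)-\frac{V(z)}z=\frac1z\int_0^z\xi V''(\xi)\,d\xi=O\big(\|y\|_\beta\,t^\beta R^{\gamma/2}\big).\label{f2}
\end{gather}
\end{lemma}

\begin{proof}
Assume $\|y\|_\beta=1$. The equation $\J_hV=y$ determines $V''$. It gives $|V''(1)|\lesssim1$ and $|V'''(h)h'|\lesssim t^{\beta-1}/\delta$. Integrating along a radius and using (Q1),
$$|V''(z)|\lesssim1+\frac1{\delta(\zeta)}\int_t^1s^{\beta-1}(t/s)^\gamma ds\lesssim\frac{t^\beta}{\delta(\zeta)}.$$
This is the first bound in \eqref{f1}. For the second primitive $V_1$ with $V_1(1)=V_1'(1)=0$, it gives $|(V_1\circ h)'|\lesssim t^{\gamma/2-1}$. So $V_1$ is bounded and extends continuously. Adding an affine function gives $V$ and the second bound.

The equality in \eqref{f2} is an integration by parts. To estimate the integral, let $\rho=\min(|\zeta-1|,1)$. We use the image under $h$ of the following path: go radially from $1$ to $1-\rho$, then along a circle to the radius through $\zeta$, then radially to $\zeta$. By (Q2), $|h|\lesssim|z|$ on the path, and $|h(1-s)|\lesssim(s/\rho)^\gamma|z|$ on its first part. So the expression in \eqref{f2} is at most a constant times
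$$\int_0^\rho(s/\rho)^\gamma s^{\beta-1}ds+\rho^\beta+\int_t^\rho s^{\beta-1}ds\lesssim t^\beta R^{|\beta|}(1+\log R)\lesssim t^\beta R^{\gamma/2}.$$
\end{proof}

\section{The fixed point operator}

Let $x_0=J(h_0)\in\B_0$.

\begin{lemma}\label{chart}
There is $K$ such that every $x\in\B_0$ near $x_0$ equals $J(h^x)$ for a unique $h^x\in\Q_K$. For $\zeta\in\overline\DD$ the value $h^x(\zeta)$ is holomorphic in $x$, and $h^x\to h_0$ uniformly as $x\to x_0$.
\end{lemma}

\begin{proof}
Let $g^x$ be the meromorphic solution of $J(g^x)=x$ with the same $1$-jet as $h_0$ at the origin. It depends holomorphically on $x$. Since $\Delta$ is a quasidisk, Ahlfors' theorem \cite{Ah} shows that $g^x$ is univalent for $x$ in a ball around $x_0$. So $g^x\circ h_0^{-1}$ is a holomorphic motion of $\Delta$.

Apply the $\lambda$-lemma on complex lines through $x_0$. The motion extends to $\overline\Delta$ and tends uniformly to the identity as $x\to x_0$. On a smaller ball it therefore omits $\infty$, and it extends to uniformly quasiconformal maps of $\C$ \cite{AIM}. Take $h^x=(g^x-g^x(1))/(1-g^x(1))$.
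\end{proof}

From now on $K$ is fixed, $(x,a)$ is close to $(x_0,a_0)$, and $h=h^x$. By (Q4) we have $|h^d|\lesssim|h|^{3/2}$. Hence $h^d$ is uniformly close to $h_0^n$, and $F_a\circ h=\phi_a(h^d)$ is well defined and locally univalent. The chain rule gives $J(F_a\circ h)=x+G(x,a)$, where
\begin{gather*}
G(x,a)=\frac{F_a''(1)}{\lambda}h'(0)\,\zeta+\zeta^2u'^2\,\sigma_a(u),\\
u=\log h,\qquad \sigma_a(u)=\frac{1-d^2}2+d^2e^{2du}S_{\phi_a}(e^{du}).
\end{gather*}
Define
$$\mathcal N(x,a)=\D^{-1}G(x,a).$$
The equation $x=\mathcal N(x,a)$ says that $h(\lambda\,\cdot)$ and $F_a\circ h$ have the same $J$. These two maps have the same $1$-jet at $0$, so
\begin{equation}\label{equiv}
x=\mathcal N(x,a)\iff h^x(\lambda\zeta)=F_a(h^x(\zeta)).
\end{equation}

\begin{proposition}\label{op}
Near $(x_0,a_0)$, the map $\mathcal N$ is holomorphic with values in $\B_0$. For $|\beta|\le\beta_0$, the derivatives of $G$ satisfy, uniformly in $(x,a)$,
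\begin{equation}\label{dG}
|D_xG\,y|\lesssim\|y\|_\beta\,t^{\beta-2}W_h,\qquad |D_\omega G\,\dot\omega|\lesssim\|\dot\omega\|_\infty\,t^{\beta-2}W_h .
\end{equation}
Thus $D_x\mathcal N$ acts boundedly on $\B_\beta$, and $D_\omega\mathcal N$ is bounded from $H^\infty(U)$ to $\B_\beta$.
\end{proposition}

\begin{proof}
The function $\sigma_a(u)$ is bounded, so $|G|\lesssim t^{-2}W_h$. By Lemma \ref{small}, $\mathcal N$ is bounded in $\B_0$. Its Taylor coefficients are holomorphic in $(x,a)$, so $\mathcal N$ is holomorphic.

The variation of $h^x$ in the direction $y$ is $V\circ h$, with $V$ as in Lemma \ref{field}. So, with $z=h(\zeta)$,
\begin{equation}\label{dGformula}
D_xG\,y=\frac{F_a''(1)}\lambda V'(1)h'(0)\zeta+\zeta^2u'^2\Big[2\sigma_a(u)\Big(V'(z)-\frac{V(z)}z\Big)+\sigma_a'(u)\frac{V(z)}z\Big].
\end{equation}
This formula also defines $D_xG$ on $\B_\beta$ for $\beta<0$. We have $|\sigma_a'(u)|\lesssim|h|^3$ and $|D_\omega\sigma_a\,\dot\omega|\lesssim|h|^3\|\dot\omega\|_\infty$. By (Q2), $|h|^2\lesssim|\zeta-1|^\beta\le t^\beta R^{\gamma/2}$. Together with Lemma \ref{field} this gives \eqref{dG}. Now apply Lemma \ref{small}.
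\end{proof}

\section{The derivative at integer orders}

Let $\K=D_x\mathcal N(x_0,a_0)$. We prove in this section that $1-\K$ is invertible.

Let $\Omega=\widehat\C\setminus\overline\Delta$. By \cite{Ah}, we may choose the quasiconformal extension $H$ of $h_0$ so that the reflection $z^*=H(1/\overline{H^{-1}(z)})$ is bi-Lipschitz near $\Gamma$. If $W$ is slow on $\DD$, then $W^*(z)=W(h_0^{-1}(z^*))$ is slow on $\Omega$.

\subsection{A dominating set}

The domain $\Delta'=e^{2\pi i/n}\Delta$ is mapped by $P$ onto $\Delta$. It is disjoint from $\overline\Delta$, because $P$ is injective on $\overline\Delta$. Hence every orbit meets $\Delta'$ at most once. For a small constant $\tau_0$ and $k\ge0$, put
$$\tau_k=\frac{\tau_0}{k+1},\qquad \zeta_k=\lambda^{-k}(1-\tau_k),\qquad b_k=e^{2\pi i/n}h_0\big(D(1-\tau_k,\tau_k/2)\big)\subset\Delta'.$$

\begin{lemma}\label{net}
If $\tau_0$ is small, there are hyperbolic balls $B_k\subset\Omega$ of a fixed radius such that $P^k(B_k)\subset b_k$ and $B_k$ is within bounded hyperbolic distance of $h_0(\zeta_k)^*$. Every point of $\Omega$ is within bounded hyperbolic distance of $E=\bigcup B_k$.
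\end{lemma}

\begin{proof}
By quasisymmetry, $b_k\subset H(D(1,A\tau_k))$ for a constant $A\ge2$ independent of $k$ and $\tau_0$. Choose $\tau_0<1$ with $2A\tau_0<c_\theta$. Then $U_k=H(D(1,2A\tau_k))$ contains none of the critical values $h_0(\lambda^j)$, $1\le j\le k$, of $P^k$. So $P^k$ has a univalent inverse branch $g_k$ on $U_k$ with $g_k(h_0(\zeta))=h_0(\lambda^{-k}\zeta)$ on $U_k\cap\overline\Delta$.

By Koebe's theorem, $g_k$ has bounded distortion on $H(D(1,A\tau_k))$. Evaluating at $h_0(1-\tau_k)$ shows that $|g_k'|\asymp\delta(\zeta_k)/\delta(1-\tau_k)$ there. Thus $g_k(b_k)$ contains a disk of radius $\asymp\delta(\zeta_k)$ and lies within $O(\delta(\zeta_k))$ of $h_0(\lambda^{-k})$. It is disjoint from $\overline\Delta$, since $P^k$ maps it into $\Delta'$. This gives $B_k$.

Finally, any $\zeta\in\DD$ is within bounded hyperbolic distance of some $\zeta_k$ with $k+1\asymp1/t(\zeta)$, because $\theta$ has bounded type.
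\end{proof}

For bounded $\nu$ with compact support, let
$$\Ca\nu(z)=\frac1\pi\iint\frac{\nu(\xi)}{z-\xi}\,dA(\xi),$$
so that $\bar\partial\Ca\nu=\nu$.

\begin{lemma}\label{rep}
Let $W$ be bounded and slow on $\DD$. Let $Z$ be holomorphic on $\Delta$, with $|Z'''(h_0)|\,\delta^2\lesssim W$. Then there is $\nu$ with $|\nu|\lesssim W^*1_E$ such that $Z-\Ca\nu$ is affine on $\Delta$.
\end{lemma}

\begin{proof}
Here the constants may depend on $Z$ and $W$. As in Lemma \ref{field}, we have $|Z''|\lesssim1/\delta$ and $|Z'|\lesssim\log(2/t)$, and $Z$ extends continuously to $\Gamma$. For $z\in\Omega$ near $\Gamma$, put
$$Z(z)=Z(z^*)+Z'(z^*)(z-z^*)+\tfrac12Z''(z^*)(z-z^*)^2 .$$
This extension is continuous, and its gradient off $\Gamma$ is square integrable. It lies in $W^{1,2}_{\rm loc}$, since this class is quasiconformally invariant and circles are removable for it among continuous functions. Outside $\overline\Delta$,
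$$|\bar\partial Z|=\tfrac12|Z'''(z^*)|\,|z-z^*|^2\,|\bar\partial z^*|\lesssim W^* .$$
Multiplying by a cutoff function, we get $Z=\Ca\nu_0$ on $\Delta$, where $\nu_0$ has compact support and $|\nu_0|\lesssim W^*1_\Omega$.

Let $Q(\xi)$ be a finite linear combination of the functions $(\xi-z)^{-3}$, $z\in\Delta$. Then $(\xi-1)^3Q(\xi)$ is bounded and holomorphic on $\Omega$, including at $\infty$. The density of spherical area with respect to hyperbolic area on $\Omega$ is slow, by Koebe's theorem. So Lemmas \ref{net} and \ref{dom} give
$$\Big|\iint\nu_0Q\,dA\Big|\lesssim\iint_E|Q|\,W^*dA .$$
By the Hahn--Banach theorem there is $\nu$ with $|\nu|\lesssim W^*1_E$ and $\iint\nu Q\,dA=\iint\nu_0Q\,dA$ for all such $Q$. Hence $(\Ca\nu)''=Z''$ on $\Delta$.
\end{proof}

\subsection{Invertibility}

For a vector field $V$ on $\Delta$, let $P_*V=(P'V)\circ(P|_\Delta)^{-1}$. For a bounded $\mu$ with compact support, let $P^*\mu=(\mu\circ P)\overline{P'}/P'$. Then
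\begin{equation}\label{pull}
\Ca(P^*\mu)=\frac{(\Ca\mu)\circ P-\Ca\mu(c)}{P'},\qquad \Ca(P^*\mu)(0)=0 .
\end{equation}
Indeed, $\Ca\mu$ has modulus of continuity $O(s\log(1/s))$, so the quotient is continuous and vanishes at $0$. It also vanishes at $\infty$, and its $\bar\partial$-derivative is $P^*\mu$. Note also that $P_*$ maps the field $z$ to the affine field $n(z-c)$.

Let $y=\J_{h_0}V\in\B_0$ with $V(0)=V(1)=0$. Differentiating the identity $\D x-G(x,a_0)=J(h(\lambda\,\cdot))-J(P\circ h)$ at $x_0$ gives
\begin{equation}\label{lin}
\D(1-\K)y\,(\zeta)=\J_{h_0}(V-P_*V)(\lambda\zeta).
\end{equation}

\begin{proposition}\label{inv}
The operator $1-\K$ is invertible on $\B_0$.
\end{proposition}

\begin{proof}
\emph{Injectivity.} Suppose $(1-\K)y=0$. By \eqref{lin}, $V-P_*V$ is affine. Assume that $V-\Ca\mu$ is affine on $\Delta$ for some $\mu$. Then $P_*V-\Ca\mu+\Ca\mu(c)$ is affine and vanishes at $c$. By \eqref{pull}, $V-\Ca(P^*\mu)$ is also affine on $\Delta$.

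Start with the function $\nu$ given by Lemma \ref{rep} for $Z=V$ and $W=1$. By induction, $V''=(\Ca((P^j)^*\nu))''$ on $\Delta$ for every $j$. Every orbit that meets $E$ ends in $\Delta$, so it meets $E$ finitely many times. Hence $(P^j)^*\nu\to0$ pointwise. These functions are uniformly bounded and supported in the filled Julia set outside $\Delta$. So $V''=0$, and $y=0$.

\emph{Surjectivity.} Given $y_1\in\B_0$, it suffices to find $y$ with $(1-\K)y=\K y_1$, since then $(1-\K)(y_1+y)=y_1$. Choose $Z$ with $\J_{h_0}Z(\lambda\zeta)=D_xG\,y_1(\zeta)$. By \eqref{dG}, Lemma \ref{rep} applies to $Z$ with $W(\zeta)=W_{h_0}(\lambda^{-1}\zeta)$. Let $\nu$ be the resulting function, and put
$$\mu=-\sum_{j\ge1}(P^j)^*\nu .$$

We claim that $\mu$ is bounded. Suppose that the orbit of $z$ meets $E$. Then it meets $\Delta'$ exactly once, at a time $m$. If $P^j(z)\in B_k$, then $j=m-k$ and $P^m(z)\in b_k$. By the definition of $b_k$, the last condition confines $k+1$ to an interval $[M,3M]$ with $M=M(z)\geq1$. For these $k$, the point $\zeta_k$ is within bounded hyperbolic distance of $\lambda^{-k}(1-\tau_0/M)$. By Lemmas \ref{net} and \ref{sum},
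$$|\mu(z)|\lesssim\sum_{M\le k+1\le3M}W(\zeta_k)\lesssim\sum_{M\le k+1\le3M}W\big(\lambda^{-k}(1-\tau_0/M)\big)\lesssim1 .$$
This proves the claim.

The function $\mu$ has compact support, vanishes on $\Delta$, and satisfies $\mu=P^*(\mu-\nu)$. Let $V=\Ca\mu$. By \eqref{pull}, $V(0)=0$ and $V-P_*V-\Ca\nu$ is constant. So $V-P_*V-Z$ is affine. This remains true when we subtract $V(1)z$ from $V$. Since $\mu$ is bounded, $|V'''(z)|\lesssim\operatorname{dist}(z,\Gamma)^{-2}$. Therefore $y=\J_{h_0}V$ lies in $\B_0$, and \eqref{lin} gives $(1-\K)y=\K y_1$.
\end{proof}

The next statement is a case of the stability of invertibility along a scale of spaces \cite{Sn}.

\begin{corollary}\label{scale}
There is $\beta\in(0,\beta_0)$ such that, for $(x,a)$ near $(x_0,a_0)$, the operator $1-D_x\mathcal N$ is invertible on $\B_\beta$ and on $\B_{-\beta}$, with uniformly bounded inverse.
\end{corollary}

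\begin{proof}
By Proposition \ref{inv} and continuity, the inverse on $\B_0$ is uniformly bounded. By (B1) and Proposition \ref{op}, the operators $T_{-s}\,D_x\mathcal N\,T_s$, $|s|<\beta_0$, are uniformly bounded on $\B_0$. They are holomorphic in $s$, as one checks on Taylor coefficients. By Cauchy's estimate they are within $O(|s|)$ of $D_x\mathcal N$. Take $s=\pm\beta$ with $\beta$ small.
\end{proof}

\section{Rescaling at the branch point}

In this section $\theta$ is a quadratic irrational, and $w$ lies in the upper half-plane $\HH$. For $h\in\Q_K$ and for holomorphic $y$ on $\DD$, put
$$h^{\langle k\rangle}(w)=\frac{h(e^{2\pi i\eps^kw})}{h(e^{-2\pi\eps^k})},\qquad y^{[k]}(w)=(2\pi i\eps^k)^2\,y(e^{2\pi i\eps^kw}).$$
By quasisymmetry, the maps $h^{\langle k\rangle}$ are precompact for locally uniform convergence on $\overline\HH$. Each limit $\eta$ as $k\to\infty$ is quasisymmetric on $\overline\HH$ and univalent on $\HH$, with $\eta(0)=0$ and $\eta(i)=1$. Below, $k$ may run along a subsequence.

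For $\tau\in\Lambda$ let $T(\tau)=\tau'/(\theta'-\theta)$, where the prime denotes Galois conjugation. Given a function $\Theta$ on $\HH$, consider the equations
\begin{equation}\label{tower}
s(w+\tau)-s(w)=\sum_{\upsilon\in\Lambda,\ 0\le T(\upsilon)<T(\tau)}\Theta(w+\upsilon)\qquad(\tau\in\Lambda,\ T(\tau)>0).
\end{equation}
They have at most one holomorphic solution with $|s|\lesssim(\operatorname{Im}w)^{-2}$, because $\Lambda$ is dense in $\mathbb R$. We denote it by $\mathcal I\Theta$ when it exists.

\begin{lemma}\label{limit}
Let $h\in\Q_K$. Suppose that $g_k(0)=0$, that $|g_k|\lesssim t^{-2}W_h$, and that $g_k^{[k]}\to\Theta$ locally uniformly. Then $(\D^{-1}g_k)^{[k]}\to\mathcal I\Theta$. If $\Theta=0$, then also
$$t^2\max_{|\zeta|=1-t}|\D^{-1}g_k|\to0$$
uniformly for $t/\eps^k$ in compact subsets of $(0,\infty)$.
\end{lemma}

\begin{proof}
By Lemma \ref{small}, $x_k=\D^{-1}g_k$ is bounded in $\B_0$. So the $x_k^{[k]}$ form a normal family, and any limit $s$ is $O((\operatorname{Im}w)^{-2})$.

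For $\upsilon\in\Lambda$, define the integer $j_k(\upsilon)$ by $\eps^k\upsilon\equiv j_k(\upsilon)\theta \pmod 1$. Conjugating gives
$$j_k(\upsilon)=\eps^{-k}T(\upsilon)-\eps^k\upsilon/(\theta'-\theta).$$
Fix $w$ and $\tau$ with $T(\tau)>0$. Put $q=j_k(\tau)\asymp\eps^{-k}$ and $\zeta=e^{2\pi i\eps^kw}$. We rescale the identity
$$x_k(\lambda^q\zeta)-x_k(\zeta)=\sum_{0\le j<q}g_k(\lambda^j\zeta).$$
Its terms become $g_k^{[k]}(w+\upsilon)$, where $|\upsilon|\le\eps^{-k}/2$ and $0\le j_k(\upsilon)<q$.

The map $\upsilon\mapsto(\upsilon,T(\upsilon))$ embeds $\Lambda$ as a lattice in $\mathbb R^2$, and $T$ is injective. So for fixed $R_0$ and large $k$, the terms with $|\upsilon|\le R_0$ are exactly those with $0\le T(\upsilon)<T(\tau)$. By Lemma \ref{sum}, the other terms contribute $O(\eps^{k/2}+R_0^{-\gamma/2})$. Hence $s$ solves \eqref{tower}.

If $\Theta=0$, the same splitting shows that $[g_k](t)\to0$ for $t/\eps^k$ in compact sets. Since $[g_k]$ is uniformly bounded, \eqref{smalleq} gives the second assertion.
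\end{proof}

The bound on the tails of \eqref{tower} in this proof is uniform over $\Q_K$.

Suppose now that $h_0^{\langle k\rangle}\to\eta$. Let $s$ be holomorphic on $\HH$ with $|s|\lesssim(\operatorname{Im}w)^{-2}$. There is a unique function $v''$ on $\eta(\HH)$ with
\begin{equation}\label{vdef}
v'''(\eta)\,\eta'^2=s,\qquad |v''(\eta)\,\eta'|\lesssim1/\operatorname{Im}w .
\end{equation}
It is obtained by integrating from $i\infty$, using the limit form of (Q1). Put
$$\mathcal Ms=(1-n^2)\Big(\frac{\eta'}\eta\Big)^2\,\frac1\eta\int_0^\eta\xi v''(\xi)\,d\xi .$$

\begin{proposition}\label{towerinj}
If $s=\mathcal I\mathcal Ms$, then $s=0$.
\end{proposition}

\begin{proof}
We first show that if $y_k$ is bounded in $\B_0$ and $y_k^{[k]}\to s_1$, then
\begin{equation}\label{conv}
(D_xG\,y_k)^{[k]}\to\mathcal Ms_1,
\end{equation}
where the derivative is taken at $(x_0,a_0)$. Let $V_k$ be the field of $y_k$, and put $v_k(z)=V_k(z_kz)/z_k$ with $z_k=h_0(e^{-2\pi\eps^k})$. By \eqref{f1}, every limit of $v_k''$ satisfies \eqref{vdef} for $s_1$. The integrals in \eqref{f2} converge by dominated convergence, with the bounds from the proof of Lemma \ref{field}. Since $\sigma_{a_0}=(1-n^2)/2$, formula \eqref{dGformula} gives \eqref{conv}.

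Now take the M\"obius maps $m_k(\zeta)=(\zeta-1)/(\pi i\eps^k(\zeta+1))$ from $\DD$ to $\HH$, and put $y_k=\zeta^2\,s(m_k)\,m_k'^2$. This sequence is bounded in $\B_0$, and $y_k^{[k]}\to s$. By \eqref{conv} and Lemma \ref{limit},
\begin{equation}\label{Ky}
(\K y_k)^{[k]}\to\mathcal I\mathcal Ms=s .
\end{equation}
So $(y_k-\K y_k)^{[k]}\to0$. Apply \eqref{conv} and the second part of Lemma \ref{limit} to this sequence. We find that
$$f_k=\K(y_k-\K y_k)=(1-\K)\K y_k$$
is bounded in $\B_0$, and that $t^2\max_{|\zeta|=1-t}|f_k|\to0$ for $t/\eps^k$ in compact sets.

Using (B2), write $f_k=f_k^-+f_k^+$, where $f_k^-$ is the sum of the blocks with $2^i\le\eps^{-k}$. With $\beta$ as in Corollary \ref{scale},
$$\|f_k^-\|_\beta=o(\eps^{-k\beta}),\qquad\|f_k^+\|_{-\beta}=o(\eps^{k\beta}).$$
The same estimates hold for $(1-\K)^{-1}f_k^{-}$ and $(1-\K)^{-1}f_k^{+}$. The sum of these two functions is $\K y_k$, because $1-\K$ is injective on $\B_{-\beta}$. Hence $t^2|\K y_k|\to0$ for $t\asymp\eps^k$. By \eqref{Ky}, $s=0$.
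\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main1}]
By Theorem \ref{zhang} and \eqref{equiv}, $x_0=\mathcal N(x_0,a_0)$. Propositions \ref{op} and \ref{inv} allow us to apply the implicit function theorem. It gives a holomorphic solution $x(a)$ of $x=\mathcal N(x,a)$ on some $\mathcal A_r$. Put $h_a=h^{x(a)}$. The functional equation and the holomorphic dependence follow from \eqref{equiv} and Lemma \ref{chart}.

Suppose that $h_a$ were holomorphic on a neighborhood of $\overline\DD$. We have
$$\lambda h_a'(\lambda\zeta)=d\,\phi_a'(h_a^d)\,h_a^{d-1}\,h_a'(\zeta).$$
Letting $\zeta\to1$ gives $h_a'(\lambda)=0$. Then $\partial\Delta_a$ has a cusp, which is impossible for a quasicircle. So the radius of convergence is $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Join $a$ to $b$ by a segment, along which $d$ is constant. The velocity $y$ of $x(\cdot)$ satisfies
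$$(1-D_x\mathcal N)\,y=D_\omega\mathcal N\,\dot\omega .$$
By Proposition \ref{op} and Corollary \ref{scale}, $y$ is bounded in $\B_\beta$. If $V$ is its field, the velocity of $\log h'$ is $V'\circ h$. Integrating \eqref{f1} along the segment gives
$$\Big|\frac{d}{d\zeta}\log\frac{h_b'}{h_a'}\Big|\lesssim t^{\beta-1}.$$
By the Hardy--Littlewood theorem, $\log(h_b'/h_a')=\log\Psi'\circ h_a$ is $\beta$-H\"older on $\overline\DD$. Since $h_a^{-1}$ is H\"older, $\log\Psi'$ is $\kappa$-H\"older on $\overline\Delta_a$, with $\kappa$ depending only on $\beta$ and $K$.

Integrate $\Psi'$ along a path in $\Delta_a$ from $z$ to $z'$ of length $O(|z'-z|)$. This gives the expansion and the Lipschitz bound. The same argument applies to $\Psi^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By Theorem \ref{main2} we may assume $\omega=0$. Write $h_d$ for $h_{(d,0)}$. We show that $h_d^{\langle k\rangle}$ converges. These maps form a normal family in $(d,w)$. Let $\eta_d$ and $\tilde\eta_d$ be two subsequential limits; both are holomorphic in $d$.

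By Theorem \ref{mcm}, $h_2^{\langle k\rangle}(w)/h_2^{\langle k\rangle}(1)$ converges for real $w$. So $\eta_2$ and $\tilde\eta_2$ are proportional on $\mathbb R$, and hence equal. Call this map $\eta$.

Apply Lemma \ref{limit} to the equation $J(h_d)=\D^{-1}G$. It gives
\begin{equation}\label{towereq}
S_{\eta_d}=\mathcal I\Big(\frac{1-d^2}2\,(\eta_d'/\eta_d)^2\Big),
\end{equation}
and the same equation for $\tilde\eta_d$. The series \eqref{tower} converge uniformly in $d$.

Suppose that the two families differ. Then for some $m\ge1$ and some $v\ne0$,
$$\eta_d-\tilde\eta_d=(d-2)^m\,v\circ\eta+O\big((d-2)^{m+1}\big),\qquad v(0)=v(1)=0 .$$
Univalent maps of $\HH$ satisfy $|f''/f'|\lesssim1/\operatorname{Im}w$ and $|S_f|\lesssim(\operatorname{Im}w)^{-2}$. By Cauchy's estimate in $d$, the function $s=v'''(\eta)\eta'^2$ is $O((\operatorname{Im}w)^{-2})$ and $v''$ satisfies \eqref{vdef}. Subtract the two equations \eqref{towereq} and compare the coefficients of $(d-2)^m$. This gives $s=\mathcal I\mathcal Ms$, so $s=0$ by Proposition \ref{towerinj}. By uniqueness in \eqref{vdef}, $v''=0$. Hence $v=0$, a contradiction.

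Thus $h_d^{\langle k\rangle}\to\eta_d$ locally uniformly on $\overline\HH$. From
$$h_d^{\langle k\rangle}(\eps w)=h_d^{\langle k\rangle}(\eps i)\,h_d^{\langle k+1\rangle}(w)$$
we get $\eta_d(\eps w)=\alpha(d)\eta_d(w)$, where $\alpha(d)=\eta_d(\eps i)\ne0$. This number is holomorphic in $d$, and $|\alpha(d)|<1$ because $\eta_d(0)=0$. Writing a small $w$ as $\eps^kw'$ with $\eps<|w'|\le1$ gives the stated limit.
\end{proof}

\appendix
\section{Dominating sets}

The following is a simple case of Luecking's theorem \cite{Lu}, with a weight. We include a proof. Balls, distances and integrals refer to the hyperbolic metric.

\begin{lemma}\label{dom}
Let $m$ be slow on $\DD$, and let $E\subset\DD$ be open. Suppose that every ball of radius $r_0$ contains a ball of radius $r_1$ that lies in $E$. Then every holomorphic $f$ with $\int_\DD|f|m<\infty$ satisfies $\int_\DD|f|m\lesssim\int_E|f|m$.
\end{lemma}

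\begin{proof}
For every $\epsilon>0$ there is $C_\epsilon$ such that
$$\int_{B(z,r_0)}|f|\le\epsilon\int_{B(z,r_0+1)}|f|+C_\epsilon\int_{E\cap B(z,r_0)}|f|$$
for all $z$ and $f$. Otherwise, move $z$ to $0$ and normalize the left side to be $1$. We obtain a sequence bounded in $L^1(B(0,r_0+1))$. It has a nonzero holomorphic limit that vanishes on a ball of radius $r_1$, which is impossible.

Multiply the inequality by $m(z)$ and integrate in $z$. Since $m$ is slow, Fubini's theorem gives
$$\int_\DD|f|m\le C\epsilon\int_\DD|f|m+CC_\epsilon\int_E|f|m,$$
with $C$ independent of $\epsilon$. Take $\epsilon=1/(2C)$.
\end{proof}

\end{document}
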